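\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}\renewcommand{\AA}{\mathbb A}\newcommand{\GG}{\mathbb G}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\Cont}{\mathrm{Cont}}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{subsection}

\title[Exponential sums, uniformly in the phase]{Bounds for $p$-adic exponential sums, uniformly in the phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

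\begin{document}

\begin{abstract}
We bound the local exponential sums modulo $p^m$ of a polynomial or power series $F$ by $m^Ap^{-mc}$, where $c$ is the log-canonical threshold of $F$ modulo $p$ and $A$ depends only on the number of variables. This holds for every prime $p$ and every $m\geq 2$, whatever the degree and the coefficients of $F$. For the global sums the degree enters polynomially. The proof rests on two inequalities for log-canonical thresholds in mixed characteristic, and uses neither resolution of singularities nor the minimal model program.
\end{abstract}

\maketitle

\section{Introduction and main results}

Extending conjectures of Igusa and of Denef and Sperber, Cluckers and Veys \cite{CV} predicted bounds for exponential sums modulo $p^m$ with a log-canonical threshold in the exponent. The bounds are uniform in $p$, in $m\geq2$, and in the residue class over which one sums. Their main theorem gives them when $m$ exceeds a certain order of vanishing by at most $2$, and Cluckers, Musta\c t\u a and Nguyen \cite{CMN} obtained all $m$. In both results the constant depends on the polynomial in the phase. We show that the bounds are uniform in the polynomial as well, at all primes, once the threshold is computed modulo $p$.

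Write $\mathrm e(w)=\exp(2\pi iw)$ for $w\in\QQ_p/\ZZ_p$. For $F\in\ZZ_p[x_1,\dots,x_n]$ and $y\in\ZZ_p^n$, the sums of \cite{CV} are
$$
S(F,p,m)=\int_{\ZZ_p^n}\mathrm e\Big(\frac{F(x)}{p^m}\Big)|dx|,\qquad
S_y(F,p,m)=\int_{y+p\ZZ_p^n}\mathrm e\Big(\frac{F(x)}{p^m}\Big)|dx|.
$$
Let $k$ be an algebraic closure of $\FF_p$. A bar denotes reduction to the residue field.

\begin{defn}
Let $Y$ be a point of $k^n$ or all of $k^n$, and let $f=(f_1,\dots,f_r)$ be polynomials over $k$, or power series if $Y=\{0\}$. Put
$$
\Cont_Y^{\geq l}(f)=\{x\in(k[t]/t^l)^n\mid x(0)\in Y,\ f(x)=0\},\qquad
c_Y(f)=\inf_{l\geq1}\frac{\codim\Cont_Y^{\geq l}(f)}{l},
$$
where the empty set has infinite codimension. Further, put
$$
\bar a_y(F)=c_{\bar y}\big(\bar F-\bar F(\bar y)\big),\qquad \bar a(F)=\inf_{b\in k}c_{k^n}(\bar F-b).
$$
\end{defn}

By Musta\c t\u a's formula \cite{Mus}, proved in positive characteristic by Zhu \cite{Zhu}, $c_Y(f)$ is the log-canonical threshold along $Y$ of the ideal generated by $f$. Both $\bar a_y(F)$ and $\bar a(F)$ lie in $[0,1]$.

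\begin{thm}\label{main}
For each $n$ there is a constant $A_n$ such that, for all primes $p$, all $m\geq2$, all $F\in\ZZ_p[x_1,\dots,x_n]$ and all $y\in\ZZ_p^n$,
\begin{equation}\label{loc}
|S_y(F,p,m)|_\CC\leq m^{A_n}p^{-m\bar a_y(F)}.
\end{equation}
For $y=0$ this also holds for all $F\in\ZZ_p[[x_1,\dots,x_n]]$. If $F$ is a polynomial of degree at most $d$, with $d\geq 1$, then
\begin{equation}\label{glob}
|S(F,p,m)|_\CC\leq (dm)^{A_n}p^{-m\bar a(F)}.
\end{equation}
\end{thm}

The proof is effective and gives $A_n=2^{O(n)}$.

The exponents in \cite{CV}, for nonconstant $F\in\ZZ[x]$, are $a(F)$ and $a_{y,p}(F)$. These are the least thresholds, in characteristic zero, of $F-F(y')$ at $y'$, for $y'$ in $\CC^n$, resp.\ in $y+p\ZZ_p^n$. Outside a finite set of primes they equal $\bar a(F)$ and $\bar a_y(F)$. Indeed, a log resolution of the singular fibres of $F$ has good reduction at almost all primes, so the threshold is constant on the strata of a smooth stratification of some $\AA^n_{\ZZ[1/M]}$, and points of the strata lift by Hensel's lemma. Thus Theorem \ref{main} gives the main theorem of \cite{CV} for every $m$, with a constant that no longer depends on $F$ in the local case and depends only on the degree in the global case. The finitely many remaining primes are covered by Igusa's bounds for fixed $p$, see \cite[Section 1]{CV}.

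Passing to the reduction is unavoidable in a bound that is uniform in $F$, as $F=p^mx^2$ shows. The exponent is attained by $F=x^d$ when $p\nmid d$ and $d\mid m$, and $F=x_1\cdots x_n$ shows that a power of $m$ is needed.

On the way we bound the number of solutions of systems of congruences.

\begin{thm}\label{count}
For each $n$ there is a constant $A_n$ such that, for all primes $p$, all $m\geq1$ and all $G_1,\dots,G_r\in\ZZ_p[[x_1,\dots,x_n]]$, the set of $x\in p\ZZ_p^n$ with $G(x)\equiv0\bmod p^m$ has measure at most $(2rm)^{A_n}p^{-mc_0(\bar G)}$. For polynomials of degree at most $d$, the set of such $x\in\ZZ_p^n$ has measure at most $(2rdm)^{A_n}p^{-mc_{k^n}(\bar G)}$.
\end{thm}

We turn to the two inequalities for thresholds. Let $W$ be the ring of Witt vectors of $k$, and let $R$ be the valuation ring of a finite extension of $W[1/p]$, with uniformizer $\varpi$. An element of $R$ has a unique Teichm\"uller expansion $\sum[x_j]\varpi^j$, and we call the $x_j$ its \emph{digits}. The digits identify $(R/\varpi^l)^n$ with $k^{nl}$. The ring operations are polynomial in the digits and their $p$-power roots, so we take varieties over $k$ up to perfection. This changes neither their topology nor their dimension. A \emph{cylinder} is the preimage in $R^n$ of a constructible subset of some $k^{nl}$. Its codimension and irreducible components are read off modulo $\varpi^l$ for any large $l$.

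\begin{lem}\label{dim}
Let $G=(G_1,\dots,G_r)$ be polynomials over $R$, or power series if $Y=\{0\}$. The cylinder of $x\in R^n$ with $\bar x\in Y$ and $G(x)\equiv0\bmod\varpi^l$ has codimension at least $l\,c_Y(\bar G)$.
\end{lem}

\begin{prop}\label{half}
Let $p$ be odd, $m\geq2$, and let $G$ be a polynomial over $W$, or a power series if $Y=\{0\}$. Let $Z\subset W^n$ be an irreducible closed cylinder of codimension $A$ on which $\bar x\in Y$ and $\ord G\geq m-1$. Suppose that the function $z=G/p^{m-1}\bmod p$ factors as
$$Z\dashrightarrow C\to\AA^1,$$
where the first map is dominant, $C$ is a smooth irreducible curve, and the second map is finite, separable and ramified at some point. Then
$$m\,c_Y(\bar G)\leq A+\tfrac12 .$$
\end{prop}

\subsection{Some context and notation}
For $n=1$, bounds with absolute constants are due to Cochrane and Zheng \cite{CZ}. In several variables, Chambille and Nguyen \cite{ChN} settled the conjecture of \cite{CV} for thresholds at most $1/2$, before the general case in \cite{CMN}. Cluckers and Nguyen \cite{CN} ask, for a related conjecture, about constants depending only on $n$ and the degree, and Nguyen \cite{Ngu} has bounds with such constants. There, a finite set of primes depending on $F$ is excluded. Over the reals, bounds for oscillatory integrals by sublevel sets, with constants depending on $n$ and the degree, are in \cite{BGZZ}.

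We fall short of the best conceivable statement in two ways. For a fixed $F$, the power of $m$ in \cite{CMN} is $m^{n-1}$, and we do not know whether \eqref{loc} holds with $C_nm^{n-1}$. Also, for rational singularities the optimal exponent exceeds $1$. In Section \ref{rat} we go beyond $1$, but not optimally.

Proposition \ref{half} plays the role of \cite[Theorem 1.1]{CMN}, which is proved over $\CC$ by the minimal model program. Our proof lets two points collide, as in the fusion construction of Beilinson and Drinfeld. Lemma \ref{dim} follows the pattern of the jet scheme proofs of semicontinuity in \cite{Mus}. Lemma \ref{roots} is a form of the theorem of Dwork and Robba \cite{DR}, and its use is modelled on cell decomposition \cite{Den}. The conjugation argument in Lemma \ref{ff} goes back to Hooley \cite{Hoo}.

After a translation we are always in one of two cases. In the \emph{local case}, $Y=\{0\}$, we put $d=m$, and $G^*$ is the sum of the terms of degree $<m$ of a power series $G$. In the \emph{global case}, $Y=k^n$, the given polynomials have degree at most $d$, and $G^*=G$. We write $\Omega=\{x\in\ZZ_p^n\mid\bar x\in Y\}$. The absolute value on $\CC_p$ satisfies $|p|=1/p$. Finally, $H\lesssim H'$ means $H\leq(2rdm)^AH'$ with $A$ depending only on $n$, where $r$ is the number of given functions.

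\section{Proofs of the main results}

We start with the geometric statements.

\begin{proof}[Proof of Lemma \ref{dim}]
Give the $j$-th digit $x_{ij}$ of $x_i$ the weight $j$. Let $\bar G_{\nu j}$ be the coefficient of $t^j$ in $\bar G_\nu(\sum_e x_{1e}t^e,\dots,\sum_e x_{ne}t^e)$. It is homogeneous of weight $j$. We claim that
\begin{equation}\label{lead}
j\text{-th digit of }G_\nu(x)=\bar G_{\nu j}+(\text{terms of weight}<j).
\end{equation}
Multiplying out, $G_\nu(x)$ is modulo $\varpi^l$ a finite sum of terms $[M]\varpi^j$, with $M$ a monomial of weight at most $j$. For given $j$, the monomials of weight exactly $j$ add up to $\bar G_{\nu j}$. Moreover
$$[u]+[v]=[u+v]+\sum_{i\geq1}[S_i(u,v)]\varpi^i,$$
with $S_i\in k[u^{1/p^\infty},v^{1/p^\infty}]$ homogeneous of degree one. So a carry moves to a higher position without gaining weight, and \eqref{lead} follows.

Now fix $\bar x\in Y$. The remaining digits have positive weights, so the dimension of a zero set is at most the dimension of the zero set of the leading forms. Hence, over each $\bar x$, the solutions modulo $\varpi^l$ have dimension at most that of the fibre of $\Cont_Y^{\geq l}(\bar G)$. The lemma follows.
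\end{proof}

The next lemma is N\'eron's smoothening process, see \cite[Section 3.2]{BLR}.

\begin{lem}\label{neron}
With $G$ as in Proposition \ref{half}, let $B$ be an irreducible component, of codimension $A_0$, of $\{x\in W^n\mid\bar x\in Y,\ \ord G(x)\geq m\}$. Then $v_B(h)=\min_{x\in B}\ord h(x)$ is a valuation on $W[x]$, and it determines $B$. There is a smooth affine $W$-scheme $\cX$ with a morphism $\cX\to\AA^n$, composed of principal open immersions and at most $A_0$ dilatations, whose Jacobian has order $A_0$ and which identifies $\cX(W)$ with a dense open subset of $B$.
\end{lem}

\begin{proof}
We may replace $G$ by $G^*$. Since $B$ is irreducible, $v_B$ is a valuation. Start with $\cX=\AA^n$. Suppose that $\cX$ is smooth and affine with irreducible special fibre, and that $\cX(W)$ is a locally closed cylinder containing a dense open subset of $B$. The functions $f$ on $\cX$ with $v_B(f)>0$ define an irreducible subvariety of the special fibre. If it is not the whole fibre, pass to a principal open subset in which it is smooth and nonempty, and adjoin the quotients $f/p$. The new scheme has the same properties, and the order of the Jacobian has increased.

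By the change of variables formula, this order is the codimension of $\cX(W)$, so it is at most $A_0$. Thus the process stops, and then $v_B$ is the order along the special fibre. So $p^m$ divides $G$ on $\cX$, and in the local case $p$ divides each $x_i$. As $\cX(W)$ is irreducible and $B$ is a component, $\cX(W)$ is dense in $B$. The construction used only $v_B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{half}]
Suppose that $m\,c_Y(\bar G)>A+\frac12$. Codimensions are integers. So by Lemma \ref{dim}, for any $b\in p^{m-1}W$ and with $\bar x\in Y$ understood:
\begin{enumerate}
\item[(a)] $\Cont_Y^{\geq m}(\bar G)$ and the set $\{G\equiv b\bmod p^m\}\subset W^n$ have codimension at least $A+1$;
\item[(b)] if $R/W$ is ramified of degree two, then $\{G\equiv b\bmod p^m\}\subset R^n$ has codimension at least $2A+2$.
\end{enumerate}
We work modulo $p^l$ with $l$ large, and put $\delta=nl-A-1$, so that $\dim Z=\delta+1$. Let $\tilde Z$ be the normalization of $Z$ and $\rho:\tilde Z\to C$ the induced morphism.

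\smallskip
\emph{Step 1: $\rho$ is surjective.}
Let $\mathcal Z$ be the normalization of the closure of
$$\{(w,(w^jx_{ij}))\mid w\in k^\times,\ x\in Z\}.$$
By \eqref{lead}, the fibre $w=0$ maps to $\Cont_Y^{\geq m-1}(\bar G)$, and $w^{m-1}z$ restricts there to the next jet equation $\bar G_{m-1}$. The components of this fibre have dimension $\delta+1$, so by (a) this equation vanishes on none of them. As $m\geq2$, the function $z$ has a pole along each of them.

Suppose that $\rho$ misses a point of $C$. Take a nonconstant function $\varphi$ on the completion of $C$ whose only pole is that point. On $\mathcal Z$ it is regular in codimension one, hence regular, and it takes finitely many values on $w=0$. It is invariant under the action of $\GG_m$ on $\mathcal Z$, and every orbit has a limit in $w=0$. So $\varphi$ is constant, a contradiction.

\smallskip
\emph{Step 2: two branches that meet.}
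Let $c_0\in C$ be a ramification point, lying over $z_0$. Using a Galois closure and an inertia element, we find a smooth affine curve $\Gamma$, a point $\omega_0\in\Gamma$, and two distinct nonconstant maps $\alpha_\pm:\Gamma\to C$ over $\AA^1$ with $\alpha_\pm(\omega_0)=c_0$. After shrinking $\Gamma$, there is a function $u$ on it that vanishes exactly at $\omega_0$.

The image of $\rho^{-1}(c_0)$ in $Z$ is nonempty, of pure dimension $\delta$. By (a), its components $B_1,B_2,\dots$ are components of $\{G\equiv p^{m-1}[z_0]\bmod p^m\}$. By Lemma \ref{neron} their valuations $v_1,v_2,\dots$ are distinct. A suitable product of polynomials gives $h\in W[x]$ for which the $v_i(h)$ are distinct. Number the components so that $v_1(h)$ is the least, and let $\cX$ be the scheme given by Lemma \ref{neron} for $B_1$. We take $l\geq2(A+1)$ and $l\geq 2v_i(h)$ for all $i$.

Let $N\subsetneq Z$ be the closure of the set of points with more than one preimage in $\tilde Z$. A component of $N$ on which $z$ is nonconstant cannot contain $B_1$. So we can choose $x^*\in\cX(W)$ on no such component, with $\ord h(x^*)=v_1(h)$.

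Let $\mathcal R\subset\Gamma\times Z\times Z$ be the image of
$$\{(\omega,x_+,x_-)\in\Gamma\times\tilde Z\times\tilde Z\mid\rho(x_\pm)=\alpha_\pm(\omega)\}.$$
It is closed, it contains $(\omega_0,x^*,x^*)$, and its components have dimension at least $2\delta+1$.

For $s=(s_0,s_1)\in k^2$ put $T=[s_0]+[s_1]p$ and $W_s=W[t]/(t^2-T)$. We write points of $W_s^n$ as $x+tx'$ with $x,x'\in W^n$. Let $\cY$ be the closure of the set of $(\omega,s,x,x')$ with $s_0\neq0$ and
$$(\omega,\ x+\tau x',\ x-\tau x')\in\mathcal R\quad\text{for some square root $\tau$ of $T$}.$$
This set is already closed over $s_0\neq0$. The components of $\cY$ have dimension at least $2\delta+3$. The group $\GG_m$ acts on $\cY$ by
$$\lambda\cdot(\omega,s,x,x')=(\omega,\lambda^{-2}s,x,[\lambda]x'),$$
and $\cY$ contains the plane $\Pi=\{(\omega_0,s,x^*,0)\mid s\in k^2\}$. Let $\Pi^\circ$ be the part $s\neq0$ of $\Pi$. On $\cY$ one has the closed condition
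\begin{equation}\label{cong}
G(x+tx')\equiv p^{m-1}[z(\alpha_+(\omega))]\bmod p^mW_s .
\end{equation}

\smallskip
\emph{Step 3: the fibre $\cY_0=\cY\cap\{u=0\}$ near $\Pi^\circ$.}
Let $\cG$ be the set of $(s,x,x')$ with $x+tx'\in\cX(W_s)$. A dilatation imposes a closed condition and shifts digits by one place, and a principal open immersion imposes an open condition. So $\cG$ is locally closed and $\GG_m$-stable. With $j=l-A-1$, the first $j$ digits of any function on $\cX$ are regular on $\cG$.

We claim that every component of $\cY_0$ meeting $\Pi^\circ$ lies in $\{\omega_0\}\times\overline\cG$. Such a component has dimension at least $2\delta+2$. For $s_0=0\neq s_1$ the ring $W_s$ is a ramified quadratic extension of $W$. So by (b) and \eqref{cong}, the part of $\cY_0$ with $s_0=0\neq s_1$ has dimension at most $2\delta+1$. Hence the general point of our component has $s_0\neq0$, and it satisfies $x+\tau x'\in B_i$ and $x-\tau x'\in B_{i'}$ for fixed $i,i'$. The norm of $h(x+tx')$ then has order at least $v_i(h)+v_{i'}(h)$ on the whole component. On $\Pi$ this norm is $h(x^*)^2$, of order $2v_1(h)$. So $i=i'=1$. For $s_0\neq0$ one has $\cX(W_s)=\cX(W)^2$, which is dense in $B_1^2$, and the claim follows.

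Next we cut out $\Pi$ in $\cG$ by $2\delta$ homogeneous equations. After shrinking $\cX$, there are \'etale coordinates $\eta=(\eta_1,\dots,\eta_n)$ on $\cX$ that define the section $x^*$ modulo every power of $p$. The condition $\eta(x+tx')\equiv0\bmod p^jW_s$ consists of $2nj$ equations, each of weight $0$ or $1$. Since $2j\geq l$, it implies by Taylor's formula that $x-x^*$ and $x'$ lie in $p^jMW^n/p^lW^n$, where $M=(\partial x/\partial\eta)(x^*)$. As $\ord\det M=A+1$, this module has length $n(l-j)-A-1$. In a basis adapted to it, twice that many digit equations force $x=x^*$ and $x'=0$. In total we have $2(nl-A-1)=2\delta$ equations $\sigma_1,\dots,\sigma_{2\delta}$.

The set $\overline\cG\setminus\cG$ is closed and stable, and it does not contain the fixed point $(0,x^*,0)$. So some invariant polynomial vanishes on it but not at this point, and hence nowhere on $\Pi$. In the affine open set $U$ that this polynomial defines, $\cG\cap U$ is closed, and the $\sigma_i$ extend to homogeneous functions on $U$. By the claim,
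\begin{equation}\label{slice}
\cY_0\cap\{\sigma=0\}=\Pi\quad\text{in a neighbourhood of }\Pi^\circ .
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
Let $\mathcal S$ be a component of $\cY\cap(\Gamma\times U)\cap\{\sigma=0\}$ containing $\Pi$. It is $\GG_m$-stable, of dimension at least $3$. By \eqref{slice} it has dimension $3$, and $u$ is nonconstant on it.

Suppose that some digit $\beta$ of $x'$ is not identically zero on $\mathcal S$. On the normalization of $\mathcal S$, consider the divisors lying above $\Pi$. Choose positive integers $e,e'$ such that $\beta^e/u^{e'}$ has a pole along none of them and is nonzero along one of them, say $E$. By \eqref{slice} and normality, this function is regular at all points above $\Pi^\circ$. The norm from $E$ to $\Pi$ of its restriction is therefore a nonzero regular function on $\Pi^\circ$, that is, a polynomial in $s_0,s_1$. It has positive weight, while $s_0$ and $s_1$ have weight $-2$. This is impossible, so $x'=0$ on $\mathcal S$.

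At a general point of $\mathcal S$ we thus have $(\omega,x,x)\in\mathcal R$ and $\alpha_+(\omega)\neq\alpha_-(\omega)$, so $x\in N$. The closure of the set of these $x$ is irreducible, it contains $x^*$, and $z$ is nonconstant on it. This contradicts the choice of $x^*$.
\end{proof}

We now pass from dimensions to measures. A function is \emph{analytic} on the polydisc $|s|<\varrho$ in $\CC_p^j$ if it is given there by one convergent power series. If such an $f$ has no zero, then
\begin{equation}\label{unit}
|f(s)-f(0)|\leq|f(0)|\,|s|/\varrho ,
\end{equation}
and in particular $|f|$ is constant.

\begin{lem}\label{roots}
Let $P$ be a monic polynomial of degree at most $D$ whose coefficients are analytic on $|s|<\varrho$ and whose discriminant has no zero there. Then the roots of $P$ are analytic on $|s|<\varrho/2D$.
\end{lem}

\begin{proof}
First suppose that the coefficients lie in the one-variable Tate algebra $\CC_p\langle s\rangle$ and that the discriminant is a unit in it. Let $E$ be the completion of $\CC_p(s)$ for the Gauss norm, and let $\partial=d/ds$. We show that $\partial$ has norm at most $D$ on any extension $L/E$ of degree at most $D$.

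By the stability theorem \cite[5.3.2]{BGR}, the residue extension has degree $[L:E]$. It is simple, like every finite extension of $k(s)$. So $\cO_L=\cO_E[u]$ for some $u$. If $\chi$ is the minimal polynomial of $u$, then
$$\sum_{i\geq0}\Tr(u^i\partial u)X^{-i-1}=-(\partial\chi)(X)/\chi(X)$$
has coefficients in $\cO_E$. So $\Tr(\cO_L\,\partial u)\subset\cO_E$. Write $\partial u=\lambda w$ with $\lambda\in\CC_p$ and $w\in\cO_L^\times$. Then $[L:E]\lambda\in\cO_E$, so $|\partial u|\leq D$, which gives the assertion.

The derivation $\partial$ acts on the \'etale algebra $\CC_p\langle s\rangle[X]/(P)$, whose supremum norm is the maximum of the norms above the Gauss norm. Hence $|\partial^iX|_{\sup}\leq D^i|X|_{\sup}$. Since $|i!|\geq2^{-i}$, the $i$-th Taylor coefficient at $0$ of any root is at most $(2D)^i|X|_{\sup}$.

In general, apply this on each line through the origin of a closed polydisc of radius less than $\varrho$. It bounds the homogeneous parts of the Taylor series of the roots, and the lemma follows.
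\end{proof}

\subsection{A tower of polynomials}\label{tower}
Let $P\in\QQ_p[x_0,\dots,x_n]$ be nonzero, of degree $\lesssim1$. Let $P_n$ be the squarefree part of $x_nP$, and let $P_{i-1}$ be the squarefree part of $x_{i-1}\operatorname{Res}_{x_i}(P_i,\partial_iP_i)$. If the variable $x_0$ is absent, we put $P_0=1$. All these polynomials are nonzero, and their degrees and that of $P$ are at most some $D\lesssim1$.

Let $\gamma$ be an analytic map on $|s|<\varrho$ such that $P_{i-1}\circ\gamma$ has no zero. By Lemma \ref{roots}, the roots $c_\nu(s)$ of $P_i(\gamma(s),\cdot\,)$ are analytic on $|s|<\varrho'=\varrho/2D$. They are everywhere distinct, so by \eqref{unit}
\begin{equation}\label{gaps}
\big|(c_\nu-c_\mu)(s)-(c_\nu-c_\mu)(0)\big|\leq|c_\nu(0)-c_\mu(0)|\,|s|/\varrho' .
\end{equation}

\begin{lem}\label{sard}
Let $m\geq2$, and let $\Omega'$ be the set of $x\in\Omega$ with $\ord G_j(x)\geq m-1$ for $j=1,\dots,r$. There are $\lesssim1$ classes $b$ modulo $p^{m-1}$ such that
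$$\int_{\Omega'}\mathrm e(F/p^m)|dx|=\sum_b\int_{\Omega'\cap\{F\equiv b\bmod p^{m-1}\}}\mathrm e(F/p^m)|dx| .$$
\end{lem}

\begin{proof}
Form the tower for the product $P$ of $F^*-x_0$ and the nonzero $G_j^*$. Let $n(z)$ be the measure of $\{x\in\Omega'\mid F(x)\equiv z\bmod p^m\}$, and put $\kappa=(2D^3)^{-n}$. We claim that if $P_0$ has no root at distance less than $\varrho$ from $z_0\in\ZZ_p$, then $n(z_0+s)=n(z_0)$ for $s\in\ZZ_p$ with $|s|<\kappa\varrho$. The lemma follows from this. Indeed, at most $D/\kappa$ classes modulo $p^{m-1}$ come within $p^{1-m}/\kappa$ of a root of $P_0$. On any other class $n$ is constant, so that class contributes zero.

To prove the claim, put $x_0(s)=z_0+s$. For almost every $x\in\QQ_p^n$ we construct power series $x_i(s)$ over $\QQ_p$, with $x_i(0)=x_i$ and depending only on $x_1,\dots,x_i$, along which no $P_i$ vanishes. Suppose that $\gamma=(x_0(s),\dots,x_{i-1}(s))$ has been constructed, and let $c_\nu$ and $\varrho'$ be as in \ref{tower}. For $w\in\QQ_p$ different from all $c_\nu(0)$, let $I(w)$ be the set of $\nu$ for which $|w-c_\nu(0)|$ is least, and put
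$$w(s)=w+\frac1{\#I(w)}\sum_{\nu\in I(w)}\big(c_\nu(s)-c_\nu(0)\big).$$
This series has coefficients in $\QQ_p$, by Galois invariance. We let $x_i(s)$ be this series for $w=x_i$.

Let $|s|<\varrho'/D^2$, and note that $|1/\#I(w)|\leq D$. For $\nu\in I(w)$ and any $\mu$ we have $|c_\nu(0)-c_\mu(0)|\leq|w-c_\mu(0)|$. So \eqref{gaps} gives $|w(s)-c_\mu(s)|=|w-c_\mu(0)|\neq0$, as required.

If $I(w)\neq I(w')$, then $|c_\nu(0)-c_\mu(0)|\leq|w-w'|$ for all $\nu\in I(w)$ and $\mu\in I(w')$. So \eqref{gaps} gives $|w(s)-w'(s)|=|w-w'|$. This equality is trivial if $I(w)=I(w')$. Thus, for $s\in\QQ_p$, the map $w\mapsto w(s)$ extends to an isometry of $\QQ_p$.

By Fubini's theorem, $x\mapsto x(s)$ preserves the measure for $|s|<\kappa\varrho$. The functions $x_i$, $F^*-x_0$ and the nonzero $G_j^*$ have no zero along our paths, so their absolute values are constant. The claim follows.
\end{proof}

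Now let $1\leq\mu\leq m$, and let $\Sigma$ be the set of $x\in\Omega$ with $\ord G_j(x)\geq\mu$ for all $j$. Form the tower for the product of the nonzero $G_j^*$. Let $\cP$ consist of the nonzero polynomials among the $G_j^*$, the $x_i$ and the $\partial_i^\nu P_i$. A \emph{cell} is a subset of $\QQ_p^n$ given by $\ord Q=e_Q$ for all $Q\in\cP$, where $e\in\ZZ^\cP$.

\begin{lem}\label{pieces}
Up to a set of measure $\lesssim p^{-nm}$, the set $\Sigma$ is a disjoint union of $\lesssim1$ pieces, each a union of cells. Each piece carries a map $\xi=(p^{-k_i}h_i)_i$ with values in $(\ZZ_p^\times)^n$, where $h_i=\partial_i^{\nu_i}P_i$, which is at most $D^n$-to-one and satisfies
$$|\operatorname{Jac}\xi|\gtrsim p^{\mu c_Y(\bar G)} .$$
\end{lem}

\begin{proof}
Let $x\in\Sigma$ be a point where no $Q\in\cP$ vanishes. Let $r_i$ be the distance from $x_i$ to the nearest root of $P_i(x_1,\dots,x_{i-1},\cdot\,)$. We first show that
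\begin{equation}\label{radii}
r_1\cdots r_n\leq(2D)^{n^2}p^{-\mu c_Y(\bar G)} .
\end{equation}
Define inductively
$$\gamma_i(s_1,\dots,s_i)=c(s_1,\dots,s_{i-1})+(x_i-c(0))(1+s_i),$$
where $c$ is a root of $P_i(\gamma_1,\dots,\gamma_{i-1},\cdot\,)$ with $|x_i-c(0)|=r_i$. By \eqref{gaps}, $\gamma_i$ meets no root. So $\gamma=(\gamma_i)_i$ is analytic on $|s|<(2D)^{-n}$, with coefficients in a finite extension of $\QQ_p$, and the $x_i$ and $G_j^*$ have constant absolute value along it.

Take an algebraic $\beta$ with $0<|\beta|<(2D)^{-n}$, and a finite extension $K/\QQ_p$ containing $\beta$ and these coefficients. Let $e$ be its ramification index, and let $K'/K$ be unramified, with $q$ elements in its residue field. Since $\gamma$ is triangular, $\gamma(\beta\cO_{K'}^n)$ has measure $q^{-e\lambda}$, where $p^{-\lambda}=|\beta|^nr_1\cdots r_n$. It lies in the cylinder of Lemma \ref{dim} with $l=e\mu$. Letting $q$ grow, we see that this cylinder has codimension at most $e\lambda$. So $\lambda\geq\mu c_Y(\bar G)$, and \eqref{radii} follows.

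By the Newton polygon, $r_i^\nu=|\nu!\,P_i(x)/\partial_i^\nu P_i(x)|$ for some $\nu\geq1$. As $|\nu!|\geq2^{-\nu}$, some $h_i=\partial_i^{\nu_i}P_i$ satisfies $|h_i/\partial_ih_i|\leq2r_i$ at $x$. Choose the least $\nu_i$ that minimizes this ratio, and put $k_i=\ord h_i(x)$. These choices depend only on the cell of $x$, and we group the cells into pieces according to $(\nu_i,k_i)_i$. The map $\xi$ is triangular, so it is at most $D^n$-to-one and $|\operatorname{Jac}\xi|=\prod|\partial_ih_i/h_i|$. The lower bound follows from \eqref{radii}.

It remains to limit the $k_i$. Let $\|h\|$ be the Gauss norm. A polynomial $h$ in one variable of degree at most $D$ satisfies $|h(w)|\geq\|h\|p^{-nDm}$ for $w\in\ZZ_p$, unless $w$ is within $p^{-nm}$ of a root. By induction on the number of variables, each $Q\in\cP$ satisfies $|Q|\geq\|Q\|p^{-n^2Dm}$ outside a subset of $\ZZ_p^n$ of measure at most $nDp^{-nm}$. We discard the cells where this fails. Then each $k_i$ takes at most $n^2Dm+1$ values for given $\nu_i$.
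\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
If $\Sigma$ is nonempty, then $c_Y(\bar G)\leq n$. Apply Lemma \ref{pieces} with $\mu=m$ and the change of variables formula.
\end{proof}

For large primes we also need an estimate over $\FF_p$.

\begin{lem}\label{ff}
There is a constant $A'$, depending only on $n$, with the following property. Let $H\geq2$ and $p>H^{A'}$. Let $V$ be a smooth geometrically irreducible variety of dimension $n$ over $\FF_p$, which is the complement of a hypersurface in a closed subvariety of $\AA^{n+2}$, both of degree at most $H$. Let $z$ be a coordinate that is nonconstant on $V$, and let $\psi$ be a nontrivial additive character of $\FF_p$. Then
$$\Big|\sum_{V(\FF_p)}\psi(z)\Big|_\CC\leq H^{A'}p^{n-1/2}.$$
Moreover, the exponent $n-1/2$ can be replaced by $n-1$, unless $z$ factors over $k$ through a ramified curve as in Proposition \ref{half}.
\end{lem}

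\begin{proof}
Over $k$, the closure of $V$ is the zero set of $n+3$ polynomials of degree at most $H$, by \cite[Proposition 3]{Hei}. By \cite[Theorem 12]{Katz}, the sum of the compactly supported Betti numbers of an Artin--Schreier sheaf on an affine variety is polynomial in the degrees of the data, when the numbers of variables and equations are fixed. So for suitable $A'$ this sum is at most $H^{A'}-1$, both for $\cL_\psi(z)$ on $V$ and for the constant sheaf on the fibres of $z$. By \cite{Del}, $H^i_c(V_k,\cL_\psi(z))$ has weights at most $i$.

Let $C\to\AA^1$ be the normalization of $\AA^1$ in the separable closure of $k(z)$ in $k(V)$. Its degree is the number of geometric components of the generic fibre of $z$, which is at most $H<p$. Hence $\cL_\psi(z)$ is geometrically nontrivial and $H_c^{2n}=0$. This gives the first bound. If the degree exceeds $1$, then the cover is ramified, because its Galois closure has degree prime to $p$.

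Suppose that the degree is $1$, and write $R^j=R^jz_!\overline\QQ_\ell$. On a dense open set $R^{2n-2}$ is $\overline\QQ_\ell(1-n)$. As $H_c^*(\AA^1_k,\cL_\psi)=0$, the group $H^1_c(\AA^1_k,R^{2n-2}\otimes\cL_\psi)$ has weights at most $2n-2$. So, by the Leray spectral sequence, an eigenvalue of weight $2n-1$ on $H^{2n-1}_c$ forces
$$H^2_c(\AA^1_k,R^{2n-3}\otimes\cL_\psi)\neq0 .$$
Such an eigenvalue cannot cancel in the $L$-function. By Galois conjugation there is then one for each of the $p-1$ nontrivial characters. So $R^{2n-3}$ has $p-1$ distinct geometric quotients of rank one on a dense open set, and its generic rank is at least $p-1$. This contradicts the bound for the Betti numbers of the fibres. Hence all weights are at most $2n-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c\leq1$ be $\bar a_0(F)$ in the local case and $\bar a(F)$ in the global case. By Lemma \ref{sard} with $\Omega'=\Omega$, it suffices to show, for each $b\in\ZZ_p$ and with $G=F-b$, that
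\begin{equation}\label{goal}
\Big|\int_\Sigma\mathrm e(G/p^m)|dx|\Big|_\CC\lesssim p^{-mc},\qquad\text{where }\Sigma=\{x\in\Omega\mid\ord G(x)\geq m-1\}.
\end{equation}
We choose $b$ in its class so that $G^*\neq0$, and we note that $c_Y(\bar G)\geq c$. By Theorem \ref{count}, the set $\Sigma$ has measure $\lesssim p^{-(m-1)c}\leq p\cdot p^{-mc}$. This proves \eqref{goal} when $p\lesssim1$. So we may assume that $p$ exceeds any given quantity which is $\lesssim1$.

Apply Lemma \ref{pieces} with $\mu=m-1$, and fix a piece with its map $\xi$. For a nonzero polynomial over $\FF_p$ of degree $\lesssim1$, the points of the piece at which it vanishes on $\bar\xi$ have measure $\lesssim p^{-1}p^{-(m-1)c}\leq p^{-mc}$. Such sets may be neglected.

\smallskip
\emph{Step 1: the cells split off.}
Any polynomial $Q$ of degree at most $D$ satisfies an irreducible relation $R_Q(\xi,Q)=0$ of degree at most $D^n$. We scale $R_Q$ to be primitive over $\ZZ_p$. For $Q\in\cP$, view $R_Q$ as a polynomial in its last variable, and let $\Delta\in\ZZ_p[\xi]$ be the product of all nonzero coefficients of all these $R_Q$, each scaled to be primitive. Then $\deg\Delta\lesssim1$. Over $\Delta\neq0$ the $x_i$ are integral and all $Q\in\cP$ are invertible. So $\xi$ is finite \'etale there, of degree at most $D^n$.

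Let $\Lambda$ be the $p$-adic completion of $\ZZ_p[\xi,1/\Delta]$, and let $\mathcal B=\Lambda[1/p]\otimes_{\QQ_p[\xi]}\QQ_p[x]$. The Newton polygon of $R_Q$ is the same at all points of $\Lambda[1/p]$. So $|Q|$ takes finitely many values on the affinoid $\operatorname{Sp}\mathcal B$. Therefore $\mathcal B$ is a product of at most $D^n$ algebras $\mathcal B_e$, where $\ord Q=e_Q$ on $\operatorname{Sp}\mathcal B_e$ for all $Q\in\cP$. In particular, up to a negligible set our piece consists of at most $D^n$ cells. Fix one of them, with its vector $e$.

\smallskip
\emph{Step 2: a cell has good reduction.}
Let $x\neq x'$ be two geometric points of $\mathcal B_e$ above the Gauss point of $\Lambda$, with the same value of $\xi$. We claim that some $p^{-e_Q}Q$ has different reductions at $x$ and $x'$. Let $i$ be the first index with $x_i\neq x_i'$. The nonzero polynomial
$$h_i\big(x_1,\dots,x_{i-1},x_i+(x_i'-x_i)X\big)-h_i(x)$$
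vanishes at $0$ and $1$. Scaled to be primitive, it has a reduction of some degree $\nu$ with $2\leq\nu<p$. The $(\nu-1)$-th derivative of this reduction has degree one, so it takes different values at $0$ and $1$. Thus $Q=\partial_i^{\nu-1}h_i\in\cP$ satisfies $|Q(x)-Q(x')|\geq\max(|Q(x)|,|Q(x')|)$, which proves the claim.

Since $p>D^{2n}$, some $\ZZ$-linear combination $\theta$ of the $p^{-e_Q}Q$ has distinct reductions at all the points of this fibre. The characteristic polynomial $\chi\in\Lambda[X]$ of $\theta$ on $\mathcal B_e$ therefore has a separable reduction, which divides $\bar R_\theta$ over $\FF_p(\xi)$. Hence the discriminant of $\bar\chi$ is a quotient of polynomials of degree $\lesssim1$. Multiply $\Delta$ by a lift of its numerator, and change $\Lambda$ and $\mathcal B_e$ accordingly. Now $\Lambda[\theta]$ is finite \'etale over $\Lambda$, and it is the ring of power-bounded elements of $\mathcal B_e$. In particular it contains $g=G^*/p^{m-1}$.

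Let $E$ be the smooth variety $\operatorname{Spec}\Lambda[\theta]/(p)$, and let $z=\bar g$. The map $(\bar\xi,\bar\theta,z)$ identifies $E$ with a union of components of $\{\bar R_\theta=\bar R_g=0,\ \bar\Delta\neq0\}$ in $\AA^{n+2}$. So its closure has degree $\lesssim1$.

Put $A=\sum_i(\ord h_i-\ord\partial_ih_i)$, computed on the cell. Consider the points of $W(\FF_q)^n$ with the orders $e$ that reduce to a given point of $E(\FF_q)$. By Hensel's lemma, $\xi$ maps them bijectively onto a residue class, so they have measure $q^{-A-n}$. Up to a negligible error, the contribution of the cell to \eqref{goal} is thus
$$p^{-A-n}\sum_{E(\FF_p)}\mathrm e(z/p).$$

\smallskip
\emph{Step 3: conclusion.}
As $E$ is smooth, its rational points lie on its geometrically irreducible components, of which there are $\lesssim1$. Let $V$ be one of them. The points of $W^n$ with the orders $e$ that reduce to $V$ form a cylinder. By the count just made, its fibres over $V$ have codimension $A+n$. So it has an irreducible component of codimension $A$ that dominates $V$. Let $Z$ be the closure of this component. Lemma \ref{dim} gives $A\geq(m-1)c$. There are three cases.

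If $z$ is constant on $V$, then $G$ is constant modulo $p^m$ on $Z$. So $A\geq mc$ by Lemma \ref{dim}, and the trivial bound shows that $V$ contributes $\lesssim p^{-A}\leq p^{-mc}$.

If $z$ is nonconstant and factors through a ramified curve, then $A+\frac12\geq mc$ by Proposition \ref{half}. By Lemma \ref{ff}, $V$ contributes $\lesssim p^{-A-1/2}\leq p^{-mc}$.

In the remaining case, Lemma \ref{ff} shows that $V$ contributes $\lesssim p^{-A-1}\leq p^{-mc}$, since $c\leq1$.

This proves \eqref{goal}. As $m\geq2$, constants depending on $n$ are absorbed by a power of $m$, and the theorem follows.
\end{proof}

\subsection{Rational singularities}\label{rat}
We end with a bound whose exponent can exceed $1$. Put
$$\bar a_y^+(F)=c_{\bar y}\big(\bar F-\bar F(\bar y),\,(\partial_1\bar F)^2,\dots,(\partial_n\bar F)^2\big).$$
In characteristic zero this threshold was studied by Cluckers, Koll\'ar and Musta\c t\u a \cite{CKM}. They showed that it exceeds $1$ exactly for rational singularities, and they used it to bound the decay of exponential sums at large primes. That bound is also uniform in $F$ and holds at all primes, at the cost of one unit in $m$.

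\begin{thm}
There is a constant $A_n$, depending only on $n$, such that for all $p$, $m$, $F$ and $y$ as in \eqref{loc},
$$|S_y(F,p,m)|_\CC\leq m^{A_n}p^{-(m-1)\bar a_y^+(F)}.$$
\end{thm}

\begin{proof}
We may take $y=0$. On a ball $x+p^{\lceil m/2\rceil}\ZZ_p^n$ in $\Omega$, the function $F$ is affine modulo $p^m$. So the ball contributes zero unless $\ord(\partial_iF)^2\geq m-1$ for all $i$, and this condition holds on all of the ball or on none of it. Apply Lemma \ref{sard} with $G_i=(\partial_iF)^2$. Then bound each term by Theorem \ref{count}, applied modulo $p^{m-1}$ to $(F-b,G_1,\dots,G_n)$.
\end{proof}

\end{document}
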